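\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\F}{\mathbb{F}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}\newcommand{\PP}{\mathbb{P}}\newcommand{\K}{\mathbb{K}}
\newcommand{\bx}{\boldsymbol{\xi}}\newcommand{\e}{\mathbf{e}}
\newcommand{\OP}{O_{\PP}}\newcommand{\oP}{o_{\PP}}
\DeclareMathOperator{\tr}{Tr}

\begin{document}
\title{Hard edge universality of the Meijer $G$ and Wright kernels\\ for random matrices with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Meijer $G$-kernel and the Wright generalized Bessel kernel describe the hard edge of products of Gaussian matrices and of Muttalib--Borodin ensembles. We replace the Gaussian entries by arbitrary centered i.i.d.\ entries of variance one, with no further moment assumption, and prove that the hard edge limit does not change. This holds for products of any fixed number of real or complex rectangular matrices, and for the model of disordered bosons, whose limit is the Wright process with $\theta=2$. The known large gap asymptotics of these kernels are therefore universal. We also find the hard edge limit of powers and of all other words in square matrices. The results follow from one coupling theorem: the inverse of an i.i.d.\ matrix equals the inverse of a Gaussian matrix up to an error that is negligible in Hilbert--Schmidt norm. For a single matrix, this removes the high moment assumption from a theorem of Tao and Vu.
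\end{abstract}

\noindent{\small{\sc AMS Subject Classification (2020)}: 60B20, 15B52, 60F05, 60G55.}

\noindent{\small{\sc Keywords}: Products of random matrices, Muttalib--Borodin ensembles, hard edge, universality, large gap probability.}

\section{Introduction and main results}
The Laguerre Muttalib--Borodin ensemble with parameters $\theta>0$ and $\alpha>-1$ is the probability density on $[0,\infty)^n$ proportional to
\begin{equation}\label{MB}
\prod_{j<k}(x_k-x_j)(x_k^\theta-x_j^\theta)\prod_{j=1}^n x_j^\alpha e^{-x_j}.
\end{equation}
Borodin \cite{B} showed that the points $n^{1/\theta}x_j$ converge to the determinantal process on $(0,\infty)$ with kernel
\[
\K^{\theta,\alpha}(x,y)=\theta(xy)^{\frac\alpha2}\int_0^1 J_{\frac{\alpha+1}{\theta},\frac1\theta}(xt)\,J_{\alpha+1,\theta}\big((yt)^\theta\big)t^\alpha dt,\qquad J_{a,b}(x)=\sum_{m\ge0}\frac{(-x)^m}{m!\,\Gamma(a+bm)}.
\]
We call it the Wright process. Its probability of having no point in $[0,s]$ satisfies
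\begin{equation}\label{gap}
\det\big(1-\K^{\theta,\alpha}|_{[0,s]}\big)=C\exp\big(-as^{2\rho}+bs^\rho+c\ln s+O(s^{-\rho})\big),\qquad s\to+\infty.
\end{equation}
Claeys, Girotti and Stivigny \cite{CGS} found $\rho,a,b$. Charlier, Lenells and Mauersberger \cite{CLM} found $c$ and $C$, and extended the expansion to all orders.

Kernels of this family arise from products of Gaussian matrices. Fix integers $\nu_0=0$ and $\nu_1,\dots,\nu_r\ge0$, and let $G_j$ be independent standard complex Gaussian matrices of size $(n+\nu_j)\times(n+\nu_{j-1})$. The squared singular values of $G_r\cdots G_1$ are determinantal \cite{AIK}. After multiplication by $n$, they converge \cite[Theorem 5.3]{KZ} to the determinantal process on $(0,\infty)$ with the Meijer $G$-kernel
\[
\K_\nu(x,y)=\int_0^1 G^{1,0}_{0,r+1}\Big(\begin{matrix}-\\-\nu_0,\dots,-\nu_r\end{matrix}\Big|ux\Big)\,G^{r,0}_{0,r+1}\Big(\begin{matrix}-\\ \nu_1,\dots,\nu_r,\nu_0\end{matrix}\Big|uy\Big)du .
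\]
This kernel also obeys a formula of the form \eqref{gap} \cite{CGS,CLM,CLM2}.

A second instance is the model of disordered bosons of Lueck, Sommers and Zirnbauer. Let $\alpha\ge0$ be an integer, $J=\big(\begin{smallmatrix}0&I_n\\-I_n&0\end{smallmatrix}\big)$, and $G$ a standard real Gaussian matrix of size $2n\times(2n+\alpha)$. The nonzero eigenvalues of $G^TJG$ are $\pm i\omega_1,\dots,\pm i\omega_n$, and the frequencies $\omega_j$ have the density \eqref{MB} with $\theta=2$; see \cite{LSZ} and also \cite{FILZ}.

These limits were all obtained from exact formulas, and it is natural to ask how universal they are. One may first change the weight in \eqref{MB}. For one-cut regular potentials, universality was proved for $\theta=1/2$ in \cite{KM}, for integer $1/\theta$ in \cite{M}, for integer $\theta$ in \cite{WZ}, and for all $\theta>0$ in \cite{W}.

One may also change the distribution of the matrix entries. This destroys the determinantal structure, and less is known. For a single matrix, Tao and Vu \cite{TV} proved hard edge universality when the entries have a finite moment of sufficiently high order. Sparse matrices and L\'evy matrices were later treated by dynamical methods \cite{CL,Lou}. For general entries of finite variance, the order $n^{-1/2}$ of the least singular value was established in \cite{RT,T}. For products and powers, the macroscopic law is universal \cite{AGT}. We are not aware of a limit law at the hard edge for a single matrix under a finite variance assumption alone, nor of one for products of non-Gaussian i.i.d.\ matrices under any moment assumption.

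\subsection{Main results}
Let $\F$ be $\R$ or $\C$. We call a random matrix \emph{standard} if its entries are independent copies of an $\F$-valued variable $\xi$, whose law does not depend on the size of the matrix and satisfies
\[
\E\xi=0,\qquad \E|\xi|^2=1,\qquad\text{and, if }\F=\C,\quad \E\xi^2=0.
\]
Different matrices may have different entry laws. A standard matrix with Gaussian entries is a \emph{Ginibre} matrix. Point processes converge in distribution for the vague topology on $[0,\infty)$.

\begin{theorem}[Products]\label{thm:prod}
Fix $r\ge1$ and integers $\nu_0=0$, $\nu_1,\dots,\nu_r\ge0$. Let $X_j$ be independent standard matrices of size $(n+\nu_j)\times(n+\nu_{j-1})$, and let $\lambda_1\le\dots\le\lambda_n$ be the squared singular values of $Y=X_r\cdots X_1$. Then $\sum_k\delta_{n\lambda_k}$ converges to a point process that depends only on $\F$ and $\nu_1,\dots,\nu_r$. If $\F=\C$, the limit is determinantal with kernel $\K_\nu$, and
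\[
\lim_{n\to\infty}\PP(n\lambda_1>s)=\det\big(1-\K_\nu|_{[0,s]}\big),\qquad s>0.
\]
\end{theorem}

\begin{theorem}[Disordered bosons]\label{thm:boson}
Fix an integer $\alpha\ge0$ and let $X$ be a real standard matrix of size $2n\times(2n+\alpha)$. Write the spectrum of $X^TJX$ as $\alpha$ zeros together with $\pm i\omega_k$, where $0\le\omega_1\le\dots\le\omega_n$. Then $\sum_k\delta_{\sqrt n\,\omega_k}$ converges to the Wright process with kernel $\K^{2,\alpha}$.
\end{theorem}

\begin{remark}[Large gap asymptotics]
Theorem \ref{thm:boson} and \eqref{gap} give, for every entry law and as $s\to+\infty$,
\[
\lim_{n\to\infty}\PP(\sqrt n\,\omega_1>s)=C\exp\Big(-\frac{9s^{4/3}}{2^{11/3}}+\frac{3(2\alpha-1)s^{2/3}}{2^{7/3}}-\frac{6\alpha^2-6\alpha+1}{36}\ln s+O(s^{-2/3})\Big),
\]
where $C$ is the constant of \cite[Theorem 1.1]{CLM} at $\theta=2$. In the same way, the expansions in \cite{CLM,CLM2} for $\K_\nu$ apply to every complex product in Theorem \ref{thm:prod}.
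\end{remark}

Both theorems are consequences of the following one. We write $A^+$ for the Moore--Penrose inverse of $A$ and $\|A\|$ for its Hilbert--Schmidt norm. We write $\sigma(A)\in\ell^2$ for its decreasing sequence of singular values, padded with zeros.

\begin{theorem}[Coupling of inverses]\label{thm:couple}
Fix $\nu\ge0$ and let $X$ be a standard $(n+\nu)\times n$ matrix. Then $X$ has rank $n$ with probability tending to one, and $\sigma(X^+)/\sqrt n$ converges in distribution in $\ell^2$ to a limit that depends only on $\F$ and $\nu$. Moreover, $X$ can be coupled with a Ginibre matrix $G$ of the same size so that
\[
\frac{\|X^+-G^+\|}{\sqrt n}\to0\qquad\text{in probability},
\]
and so that $(QXP,QGP)$ has the law of $(X,G)$ for all permutation matrices $P,Q$.
\end{theorem}

The coupling also handles repeated factors, for which we know of no exact formula even in the Gaussian case.

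\begin{theorem}[Powers and words]\label{thm:word}
Let $X_1,\dots,X_k$ be independent standard $n\times n$ matrices and let $Y=X_{i_1}\cdots X_{i_r}$ be a fixed word in them. Then $\sigma(Y^+)/\sqrt n$ converges in distribution in $\ell^2$. Its limit is also the limit in distribution, as $K\to\infty$, of
\begin{equation}\label{wordlimit}
\sigma\big(D_{i_r}\Gamma_{i_r,i_{r-1}}D_{i_{r-1}}\cdots\Gamma_{i_2,i_1}D_{i_1}\big).
\end{equation}
Here the $\Gamma_{a,b}$ are $K\times K$ Ginibre matrices, each $D_a$ is diagonal and holds the first $K$ terms of a copy of the limit in Theorem \ref{thm:couple} with $\nu=0$, and all these matrices are independent.
\end{theorem}

\begin{remark}[Scope]
Finite variance is the least that is needed to state these theorems. We obtain no rate of convergence, so the large gap formulas are iterated limits. Among the Wright processes we reach $\theta=2$ and the Bessel case $\theta=1$; the triangular matrix models for other $\theta$ are not treated. The proofs use that the entries of each factor are identically distributed.
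\end{remark}

\subsection{Outline of proofs}
We expose the columns of a matrix one at a time, as in Girko's method of perpendiculars \cite{G}, and follow the distance from a fixed unit vector to their span. When the span has codimension $m$, the next column multiplies the squared distance by about $1-1/m$ on average. The error in $1/m$ is only a factor $1+o(1)$, but over all steps this costs just $n^{o(1)}$. So normal vectors are delocalized at the scale $n^{-1/2+\epsilon}$ in every fixed direction, under two moments only.

It follows that $X^+/\sqrt n$ is close to a matrix of bounded rank, whose left and right singular vectors have Gaussian empirical distributions. Permuting rows and columns then matches $X^+$ with $G^+$. In a product, the permutation invariance of the coupling lets us insert random permutations between the factors. Each gains the factor $n^{-1/2}$ that is needed to keep the error negligible. The constant vector is fixed by all permutations, and it is controlled by delocalization.

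\subsubsection{Comparison with the approach of \cite{TV}}
We take two ideas from Tao and Vu. A few sampled rows of $X^+$ nearly determine its large singular values, and these rows can be computed from a small, nearly Gaussian matrix (Lemma \ref{lem:sv}). They use a sample of polynomially growing size, which requires a quantitative central limit theorem and high moments. We keep the sample size fixed while $n\to\infty$, and use uniform integrability instead. Identity \eqref{probe} plays the role of their bound on correlations between distances. For subgaussian entries, delocalization and asymptotic normality of the normal vector of a random hyperplane are due to Nguyen and Vu \cite{NV}.

\subsection{Organization of the paper}
Section \ref{sec:pre} contains estimates for sums of independent variables. Sections \ref{sec:deloc} and \ref{sec:frames} describe the orthogonal complement of the columns of a standard matrix. Theorem \ref{thm:couple} is proved in Section \ref{sec:couple}. Theorems \ref{thm:prod}, \ref{thm:boson} and \ref{thm:word} are proved in Sections \ref{sec:prod}, \ref{sec:boson} and \ref{sec:word}.

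\section{Preliminary results}\label{sec:pre}
We write $|v|$ for the Euclidean norm and $\gamma_d$ for the standard Gaussian law on $\F^d$. ``With high probability'' means with probability tending to one, and $\OP,\oP$ have their usual meaning. For variables $a_{n,L}\ge0$ we write $a_{n,L}\rightsquigarrow0$ if
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\PP(a_{n,L}>\epsilon)=0\qquad\text{for all }\epsilon>0.
\]
A \emph{frame} is a matrix with orthonormal columns. We use freely that the adjoint of a standard matrix is standard, and Mirsky's inequality $|\sigma(A)-\sigma(B)|\le\|A-B\|$. Let $\bx\in\F^N$ have independent coordinates distributed as $\xi$.

\begin{lemma}\label{lem:basic}
{\upshape(a)} The variables $|a^*\bx|^2$, with $N\ge1$ and $|a|=1$, are uniformly integrable.

{\upshape(b)} For $\eta>0$, $\PP(|P\bx|^2>(1+\eta)m)\to0$ as $m\to\infty$, uniformly in $N$ and in the orthogonal projection $P$ of rank $m$.

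{\upshape(c)} If $d$ is fixed and $V_N$ are $N\times d$ frames whose largest row norm tends to zero, then the law of $V_N^*\bx$ converges to $\gamma_d$.
\end{lemma}
\begin{proof}
Write $\xi=\xi'+\xi''$, where $\xi'$ is $\xi1_{|\xi|\le T}$ minus its mean. Then $\E|\xi'|^2\le1$, and $\delta_T:=\E|\xi''|^2\to0$ as $T\to\infty$. Part (a) follows from $\E|a^*\bx'|^4\le C_T$ and $\E|a^*\bx''|^2=\delta_T$. The variable $|P\bx'|^2$ has mean at most $m$ and variance at most $C_T\|P\|^2=C_Tm$, while $\E|P\bx''|^2=\delta_Tm$. Letting $m\to\infty$ and then $T\to\infty$ gives (b). Part (c) is Lindeberg's theorem.
\end{proof}

The next estimate is obtained by Esseen's smoothing method.

\begin{lemma}\label{lem:small}
Fix $d\ge12$. Let $V$ be an $N\times d$ frame with rows of norm at most $N^{-1/3}$, and put $\zeta=V^*\bx$. Uniformly in $V$ as $N\to\infty$,
\[
\PP(|\zeta|<N^{-1/4})=O(N^{-3}),\qquad \E\big[|\zeta|^{-4};\,|\zeta|\ge N^{-1/4}\big]\le Cd^{-2}+o(1),
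\]
where $C$ depends only on the law of $\xi$.
\end{lemma}
\begin{proof}
There is $c>0$ such that $|\E e^{i\operatorname{Re}(\bar t\xi)}|\le e^{-c|t|^2}$ for $t\in\F$, $|t|\le c$. The coordinates of $Vu$ are bounded by $N^{-1/3}|u|$. Hence $|\E e^{i\operatorname{Re}(u^*\zeta)}|\le e^{-c|u|^2}$ for $|u|\le cN^{1/3}$. View $\F^d$ as a real space, and let $g$ be an independent standard Gaussian vector in it. For $t\ge N^{-1/4}$,
\[
\PP(|\zeta|\le t)\le2\,\E e^{-|\zeta|^2/2t^2}=2\,\E e^{i\operatorname{Re}(g^*\zeta)/t}\le2(1+2c/t^2)^{-d/2}+2\,\PP(|g|>cN^{1/12}).
\]
The last term is $O(N^{-3})$, and $t=N^{-1/4}$ gives the first claim. For the second, integrate against $4t^{-5}dt$ over $[N^{-1/4},\infty)$ and use $\int_0^\infty u(1+2cu)^{-d/2}du\le Cd^{-2}$.
\end{proof}

\section{Delocalization of normal vectors}\label{sec:deloc}
Let $x_1,x_2,\dots$ be independent copies of $\bx$. Define subspaces $\F^N=E_0\supset E_1\supset\cdots$ with $\dim E_k=N-k$ as follows. Put $E_{k+1}=E_k\cap x_{k+1}^\perp$, unless $x_{k+1}\perp E_k$. In that case, let $E_{k+1}$ be a hyperplane of $E_k$ chosen by a fixed measurable rule. Thus $E_k$ is orthogonal to $x_1,\dots,x_k$, and it is their full orthogonal complement if they are linearly independent. Let $P_k$ be the orthogonal projection onto $E_k$.

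\begin{proposition}[Delocalization in every direction]\label{prop:deloc}
Fix $d\ge1$ and $\epsilon,D>0$. Uniformly over deterministic unit vectors $w\in\F^N$,
\[
\PP\big(|P_{N-d}w|>N^{-1/2+\epsilon}\big)=O(N^{-D}).
\]
\end{proposition}
\begin{proof}
Let $t_k=|P_kw|^2$, which is nonincreasing in $k$. Condition on $x_1,\dots,x_k$, write $\E_k$ for the conditional expectation, and put $m=N-k$. Suppose that $t_k>0$, and set
\[
a=P_kw/|P_kw|,\qquad A=|a^*x_{k+1}|^2,\qquad B=|P_kx_{k+1}|^2 .
\]
If $B>0$, then $t_{k+1}=t_k(1-A/B)$. If $B=0$, then $A=0$. In both cases, for any $T,\eta>0$,
\[
t_{k+1}\le t_k\Big(1-\frac{A'}{(1+\eta)m}\Big),\qquad A':=\min(A,T)\,1_{B\le(1+\eta)m}.
\]
Since $\E_kA=1$, Lemma \ref{lem:basic}(a),(b) provides $T=T(\eta)$ such that $\E_kA'\ge1-\eta$ for all large $m$. Let $p\ge1$ be an integer. We have $(1-x)^p\le1-px+p^2x^2$ on $[0,1]$, so for $m\ge m_0(p,\eta)$,
\[
\E_k\,t_{k+1}^p\le t_k^p\Big(1-\frac{p(1-\eta)}{(1+\eta)m}+\frac{p^2T^2}{m^2}\Big)\le t_k^p\Big(1-\frac{p(1-3\eta)}m\Big).
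\]
Multiply these bounds over $\max(m_0,d+1)\le m\le N$, and use monotonicity for the remaining steps. This gives $\E t_{N-d}^p=O(N^{-p(1-3\eta)})$. Markov's inequality with $\eta=\epsilon/3$ and $p\ge D/\epsilon$ completes the proof.
\end{proof}

\begin{proposition}[Rows of the inverse]\label{prop:rows}
Fix $d\ge12$ and let $Z$ be a standard $N\times(N-d)$ matrix. There is an event $\Omega$ of high probability, determined by $Z$, on which $Z$ is injective and such that the rows $R_j$ of $Z^+$ satisfy
\[
\E\big[1_\Omega|R_j|^4\big]\le Cd^{-2}+o(1)
\]
uniformly in $j$. In particular, $\E[1_\Omega\|Z^+\|^2]\le(C'/d+o(1))N$. The constants $C,C'$ do not depend on $d$.
\end{proposition}
\begin{proof}
Let $z_j$ be the $j$th column. Apply the construction above to the other columns, and let $V_j$ be a frame of the resulting subspace of dimension $d+1$. It is independent of $z_j$. Let $\Omega_j$ be the event that all rows of $V_j$ have norm at most $N^{-1/3}$ and that $|V_j^*z_j|\ge N^{-1/4}$. Proposition \ref{prop:deloc}, applied to the coordinate vectors, and Lemma \ref{lem:small} give $\PP(\Omega_j^c)=O(N^{-3})$.

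Put $\Omega=\bigcap_j\Omega_j$. The distance from $z_j$ to the span of the other columns is at least $|V_j^*z_j|$. On $\Omega$, therefore, $Z$ is injective, and this distance equals $1/|R_j|$. Now apply Lemma \ref{lem:small} again.
\end{proof}

A \emph{normal frame} of $Z$ is an $N\times d$ frame $V$ which, given $Z$, is uniformly distributed among the frames with $Z^*V=0$. Its rows are exchangeable. For $d\ge12$, the last two propositions show that with high probability $V$ spans the orthogonal complement of the range of $Z$ and has rows of norm at most $N^{-1/3}$. Let $X_0$ be an independent standard $N\times\ell$ matrix with $\ell$ fixed. Lemma \ref{lem:basic}(c) then gives
\begin{equation}\label{clt}
V^*X_0\ \text{ converges in distribution to a }d\times\ell\text{ Ginibre matrix}.
\end{equation}

\section{Asymptotics of normal frames}\label{sec:frames}
For an $N\times d$ frame $V$, let $\mu_V$ be the empirical law of the rows of $\sqrt NV$. Let $W_2$ be the quadratic Wasserstein distance. Since $\gamma_d$ is rotation invariant, $W_2(\mu_V,\gamma_d)$ depends only on the range of $V$, and it does so continuously.

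\begin{proposition}[Normal frames are Gaussian]\label{prop:frame}
Fix $d\ge12$ and let $V$ be a normal frame of a standard $N\times(N-d)$ matrix $Z$. Let $V_0$ consist of the first $\ell$ rows of $V$, and put $S=\frac N\ell V_0^*V_0$. Then

{\upshape(a)} $\|S-I\|\rightsquigarrow0$, where first $N\to\infty$ and then $\ell\to\infty$;

{\upshape(b)} $W_2(\mu_V,\gamma_d)\to0$ in probability.
\end{proposition}
\begin{proof}
Take $\ell\ge d+12$. Split $Z$ into its first $\ell$ rows $Z_0$ and the rest $Z_1$, and split $V$ likewise. Then
\begin{equation}\label{split}
Z_0^*V_0+Z_1^*V_1=0 .
\end{equation}
The matrix $Z_1^*$ is standard and has $\ell-d$ more rows than columns.

\emph{Step 1: uniform integrability.} In this step $\ell=d+12$. Let $\Omega$ and $R_j$ be given by Proposition \ref{prop:rows} for $Z_1^*$. On $\Omega$,
\begin{equation}\label{probe}
V_1=-(Z_1^*)^+Z_0^*V_0 .
\end{equation}
So the $j$th row of $\sqrt NV_1$ has squared norm at most $q_j\Theta$, where $q_j=|R_jZ_0^*|^2$ and $\Theta=N\|V_0\|^2$. By exchangeability, $\E\Theta=\ell d$.

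Write $q_j=|R_j|^2\tau_j$. Given $Z_1$, the variable $\tau_j$ is a sum of $\ell$ variables of the kind in Lemma \ref{lem:basic}(a). If $q_j>T^2$, then $|R_j|^2>T$ or $\tau_j>T$. Hence
\[
\E\big[1_\Omega q_j;\,q_j>T^2\big]\le\frac\ell T\,\E\big[1_\Omega|R_j|^4\big]+\delta(T)\,\E\big[1_\Omega|R_j|^2\big],
\]
where $\delta(T)\to0$ as $T\to\infty$. The expectations on the right are bounded uniformly in $j$ and $N$. The first $\ell$ rows contribute $\|V_0\|^2=\Theta/N\to0$ to the second moment of $\mu_V$. Therefore, as $N\to\infty$ and then $T\to\infty$,
\begin{equation}\label{UI}
\int_{|v|>T}|v|^2\,d\mu_V(v)\rightsquigarrow0 .
\end{equation}

\emph{Step 2: sampling.} Let $\mu^\ell$ be the empirical law of the rows of $\sqrt NV_0$. Given $\mu_V$, these rows are $\ell$ draws without replacement from $\mu_V$. So, for bounded $f$,
\begin{equation}\label{sample}
\E\Big|\int f\,d\mu^\ell-\int f\,d\mu_V\Big|^2\le\frac{\sup|f|^2}\ell .
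\end{equation}
We have $\int v^*v\,d\mu^\ell=S$ and $\int v^*v\,d\mu_V=I$. Apply \eqref{sample} to the entries of $v^*v\,1_{|v|\le T}$. The part $|v|>T$ is controlled by \eqref{UI} for both measures, because $\E[\mu^\ell\,|\,\mu_V]=\mu_V$. This proves (a).

\emph{Step 3: identification.} Let $W$ be a normal frame of $Z_1^*$, independent of $Z_0$. By \eqref{split}, $(W^*Z_0^*)V_0=0$. By \eqref{clt}, $W^*Z_0^*$ converges to an $(\ell-d)\times\ell$ Ginibre matrix. Its kernel therefore converges in distribution to a uniformly distributed $d$-dimensional subspace of $\F^\ell$. When this kernel has dimension $d$ and $S$ is invertible, $\sqrt{N/\ell}\,V_0=US^{1/2}$ with $U$ a frame of the kernel. In that case $W_2(\mu^\ell,\mu_U)\le\|S^{1/2}-I\|$.

A uniformly distributed subspace has the frame $\Gamma(\Gamma^*\Gamma)^{-1/2}$, with $\Gamma$ an $\ell\times d$ Ginibre matrix. By the law of large numbers, the empirical law of this frame tends to $\gamma_d$ in $W_2$ as $\ell\to\infty$. Together with (a), this gives $W_2(\mu^\ell,\gamma_d)\rightsquigarrow0$. By \eqref{sample}, $\mu_V\to\gamma_d$ weakly in probability. Both measures have second moment $d$, so (b) follows.
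\end{proof}

\section{Proof of Theorem \ref{thm:couple}}\label{sec:couple}
Put $A=X^+/\sqrt n$ and fix $L\ge\nu+12$. Write $X=(X_0,Z)$, where $X_0$ consists of the first $L$ columns, and let $V$ be a normal frame of $Z$. Let $Z'$ be $X$ without its first $L$ rows, and let $U$ be a normal frame of $Z'^*$. The frames $V$ and $U$ have $L+\nu$ and $L-\nu$ columns.

\begin{lemma}\label{lem:lowrank}
With high probability, $X$ is injective and the first $L$ rows of $X^+$ form the matrix $M^+V^*$, where $M=V^*X_0$. Moreover,
\[
\|A(I-VV^*)\|\rightsquigarrow0,\qquad\|(I-UU^*)A\|\rightsquigarrow0 .
\]
\end{lemma}
\begin{proof}
With high probability $Z$ and $Z'^*$ are injective by Proposition \ref{prop:rows}, and $M$ is injective by \eqref{clt}. We work on this event, where $X$ is injective too.

The vector $X^+b=(y_0,y_1)$ minimizes $|b-X_0y_0-Zy_1|$. Minimizing first over $y_1$ leaves $|V^*b-My_0|$, so $y_0=M^+V^*b$.

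Next, $I-VV^*=ZZ^+$, and $X^+Z$ consists of columns of the identity. Hence $\|X^+(I-VV^*)\|=\|Z^+\|$. Similarly $I-UU^*=Z'^+Z'$, and $Z'X^+$ consists of rows of the orthogonal projection $XX^+$. Hence $\|(I-UU^*)X^+\|\le\|Z'^+\|$. Proposition \ref{prop:rows} and Markov's inequality finish the proof.
\end{proof}

\begin{lemma}\label{lem:sv}
The sequence $\sigma(A)$ converges in distribution in $\ell^2$, and the limit depends only on $\F$ and $\nu$. In particular, $\|A\|=\OP(1)$.
\end{lemma}
\begin{proof}
Let $B=(I-UU^*)A$. For $\ell\ge\nu+12$, let $A_0,B_0,U_0$ be the first $\ell$ rows of $A,B,U$. Put $A'=\sqrt{n/\ell}\,A_0$ and $S=\frac n\ell U_0^*U_0$. By Lemma \ref{lem:lowrank} with $\ell$ in place of $L$, and by \eqref{clt},
\begin{equation}\label{corner}
\sigma(A')\to\sigma(\Gamma_\ell^+)/\sqrt\ell\qquad\text{in distribution as }n\to\infty,
\end{equation}
where $\Gamma_\ell$ is an $(\ell+\nu)\times\ell$ Ginibre matrix. We have $A_0=U_0U^*A+B_0$, and $\sqrt{n/\ell}\,U_0U^*A$ has the singular values of $S^{1/2}U^*A$. Thus
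\begin{equation}\label{compare}
|\sigma(A')-\sigma(A)|\le\|S^{1/2}-I\|\,\|A\|+\sqrt{n/\ell}\,\|B_0\|+\|B\| .
\end{equation}
Permuting the columns of $X$ permutes the rows of $B$. These rows are therefore exchangeable, and the conditional mean of $\frac n\ell\|B_0\|^2$ given $\|B\|$ is $\|B\|^2$. So the last two terms in \eqref{compare} are small in probability for large $L$, uniformly in $\ell$. For fixed $L$, Proposition \ref{prop:frame}(a) shows that $\|S^{1/2}-I\|$ is small in probability for large $\ell$.

When $\|S^{1/2}-I\|\le\frac12$, \eqref{compare} gives $\|A\|\le2(\|A'\|+\sqrt{n/\ell}\,\|B_0\|+\|B\|)$. With \eqref{corner}, this proves $\|A\|=\OP(1)$. Returning to \eqref{compare}, we get $|\sigma(A')-\sigma(A)|\rightsquigarrow0$ as $n\to\infty$ and then $\ell\to\infty$. Hence the laws of $\sigma(A)$ form a Cauchy sequence for the Prokhorov metric on $\ell^2$. Their limit is the limit as $\ell\to\infty$ of the right-hand side of \eqref{corner}.
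\end{proof}

We now construct the coupling. A tilde marks the objects attached to a Ginibre matrix $G$. By Lemma \ref{lem:sv} and Skorokhod's theorem, $X$ and $G$ can be coupled so that $|\sigma(A)-\sigma(\tilde A)|\to0$ in probability. Put $K=U^*AV$. Lemma \ref{lem:lowrank} gives
\[
\|A-UKV^*\|\rightsquigarrow0,\qquad\|\tilde A-\tilde U\tilde K\tilde V^*\|\rightsquigarrow0 .
\]
We rotate the four frames within their ranges so that $K$ and $\tilde K$ become diagonal, with decreasing nonnegative entries. Then $\|K-\tilde K\|=|\sigma(K)-\sigma(\tilde K)|\rightsquigarrow0$.

These rotations do not affect Proposition \ref{prop:frame}(b). So $W_2(\mu_U,\mu_{\tilde U})$ and $W_2(\mu_V,\mu_{\tilde V})$ tend to zero in probability for fixed $L$. By Birkhoff's theorem, the optimal transport between two empirical laws with equally many points is realized by a permutation. Hence there are random permutation matrices $P,Q$ with $\|U-P\tilde U\|+\|V-Q\tilde V\|\to0$ in probability. Since
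\[
\|UKV^*-P\tilde U\tilde K\tilde V^*Q^*\|\le\|K-\tilde K\|+\big(\|U-P\tilde U\|+\|V-Q\tilde V\|\big)\|\tilde A\|,
\]
we obtain $\min_{P,Q}\|A-P\tilde AQ^*\|\rightsquigarrow0$. This minimum does not depend on $L$, so it tends to zero in probability.

Let $P,Q$ attain the minimum, and note that $PG^+Q^*=(QGP^*)^+$. Take uniform permutation matrices $P',Q'$, independent of each other and of everything else. The required pair is
\[
\big(Q'XP'^*,\ Q'QG(P'P)^*\big).
\]
Its first component has the law of $X$. Its second has the law of $G$, because $(Q'Q,P'P)$ is uniform and independent of $G$. Its joint law is invariant under permutations, and the distance between the two inverses is $\oP(\sqrt n)$. \qed

\section{Proof of Theorem \ref{thm:prod}}\label{sec:prod}
From now on, independent standard matrices are coupled with Ginibre matrices by independent applications of Theorem \ref{thm:couple}. A superscript $G$ marks the Gaussian version of a quantity. Inverses of square standard matrices exist with high probability; elsewhere they are read as Moore--Penrose inverses. Let $e_1,\dots,e_n$ be the coordinate vectors and put $\e=n^{-1/2}(1,\dots,1)^T$.

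\subsection{Products of square matrices}
\begin{lemma}\label{lem:entries}
Let $X$ be a standard $n\times n$ matrix and let $\epsilon>0$. With high probability,
\[
|X^{-1}w|+|w^*X^{-1}|\le n^\epsilon,\qquad|e_j^*X^{-1}w|+|w^*X^{-1}e_j|\le n^{-1/2+\epsilon}
\]
for all $j$ and all $w\in\{e_1,\dots,e_n,\e\}$.
\end{lemma}
\begin{proof}
The $j$th row $R_j$ of $X^{-1}$ annihilates all columns of $X$ except the $j$th. Proposition \ref{prop:deloc} with $d=1$ and a union bound give $|R_jw|\le n^{-1/2+\epsilon/3}|R_j|$ for all $j,w$ with high probability. Summing squares, $|X^{-1}w|\le n^{-1/2+\epsilon/3}\|X^{-1}\|=\OP(n^{\epsilon/3})$. The same holds for $X^*$. In particular $\max_j|R_j|=\OP(n^{\epsilon/3})$, and the bounds follow.
\end{proof}

\begin{proposition}\label{prop:square}
Let $X_1,\dots,X_r$ be independent standard $n\times n$ matrices. Let $B_0,\dots,B_r$ be deterministic, with $\|B_j\|=O(\sqrt n)$ and $|B_j\e|+|B_j^*\e|=O(1)$. Then $W=B_0X_1^{-1}B_1\cdots X_r^{-1}B_r$ satisfies
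\[
\|W^G\|=\OP(\sqrt n),\qquad\|W-W^G\|=\oP(\sqrt n).
\]
\end{proposition}
\begin{proof}
Let $P$ be a uniform permutation matrix. Then $P\e=\e$. For $b\perp\e$ we have $\E Pb=0$ and $\E(Pb)(Pb)^*=|b|^2(I-\e\e^*)/(n-1)$; compare \cite{H}. So, for deterministic $A$ and $B$,
\begin{equation}\label{hoeff}
\E\|APB\|^2\le\frac{\|A\|^2\|B\|^2}{n-1}+|A\e|^2|B^*\e|^2 .
\end{equation}
Call a random matrix $A$ \emph{tame} if $\|A\|=\OP(\sqrt n)$ and $|A\e|+|A^*\e|=\OP(n^\epsilon)$ for every $\epsilon>0$. Suppose that $A,B$ are tame and that $P$ is independent of $(A,B)$. Applying \eqref{hoeff} conditionally to $APB$, $AP(B\e)$ and $(\e^*A)PB$ shows that $APB$ is tame. If moreover $\|A\|$ or $\|B\|$ is $\oP(\sqrt n)$, then so is $\|APB\|$.

The matrices $B_j$, $X_j^{-1}$, $G_j^{-1}$ and $\Delta_j=X_j^{-1}-G_j^{-1}$ are tame by Theorem \ref{thm:couple} and Lemma \ref{lem:entries}, and $\|\Delta_j\|=\oP(\sqrt n)$. Now write
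\[
W-W^G=\sum_{j=1}^rB_0X_1^{-1}\cdots B_{j-1}\Delta_jB_j\cdots G_r^{-1}B_r .
\]
In each term the random factors are independent, and their laws are invariant under permutations on both sides. Inserting independent uniform permutations between all consecutive factors therefore leaves the law of the term unchanged. Induction on the number of factors shows that each term is $\oP(\sqrt n)$. The same argument bounds $W^G$.
\end{proof}

\subsection{Rectangular factors}
Let $\kappa=\max_j\nu_j$, $N=n+\kappa$ and $m=\sum_{j=0}^r(\kappa-\nu_j)$. Realize $X_j$ as the upper left corner of a standard $N\times N$ matrix $\hat X_j$. Couple $\hat X_j$ with $\hat G_j$, and let $G_j$ be the corresponding corner of $\hat G_j$. For $\delta\in\R$, let $D_j$ be diagonal, with $n+\nu_j$ entries $1$ followed by $\kappa-\nu_j$ entries $\delta/\sqrt n$. Define
\[
Y(\delta)=D_r\hat X_rD_{r-1}\cdots\hat X_1D_0,\qquad f(\delta,z)=\frac{\det\big(Y(\delta)^*Y(\delta)+z/n\big)}{|\det Y(1)|^2}.
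\]
The denominator is nonzero with high probability, and $Y(0)$ is $Y$ padded with zeros. By the Cauchy--Binet formula, each minor of $Y(\delta)$ is a polynomial in $\delta$ of degree at most $m$. The coefficients of $f$ in $z$ are multiples of sums of squared moduli of such minors. So $f$ is a polynomial in $\delta$ of degree at most $2m$.

For fixed $\delta>0$, put $W=Y(\delta)^{-1}$. Then $f(\delta,z)=\delta^{2m}\det(I+zWW^*/n)$. Proposition \ref{prop:square} applies with $B_j=D_j^{-1}$. It shows that $WW^*/n$ has trace norm $\OP(1)$ and differs from its Gaussian version by $\oP(1)$ in trace norm. Consequently, uniformly for $z$ in compact subsets of $\C$,
\begin{equation}\label{fclose}
f^G(\delta,z)=\OP(1),\qquad f(\delta,z)-f^G(\delta,z)=\oP(1).
\end{equation}
Lagrange interpolation at $\delta=1,\dots,2m+1$ extends \eqref{fclose} to $\delta=0$.

The coefficient of $z^\kappa$ in $f(0,z)$ is $c_n=n^{-\kappa}\det(Y^*Y)/|\det Y(1)|^2$. When $c_n\ne0$,
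\[
f(0,z)=c_nz^\kappa q(z),\qquad q(z)=\prod_{k=1}^n\Big(1+\frac z{n\lambda_k}\Big).
\]

\begin{lemma}\label{lem:cn}
We have $1/c_n^G=\OP(1)$.
\end{lemma}
\begin{proof}
Let $O_j$ be a frame of the range of $G_j\cdots G_1$, with $O_0=I_n$, and put $H_j=G_jO_{j-1}$. Then
\[
c_n^G=\prod_{j=1}^r\frac{n^{\kappa-\nu_j}\det(H_j^*H_j)}{|\det\hat G_j|^2}.
\]
Condition on $\hat G_1,\dots,\hat G_{j-1}$ and use the rotation invariance of $\hat G_j$. The law of the $j$th factor is then unchanged if $H_j$ is replaced by the upper left $(n+\nu_j)\times n$ corner $H$ of $\hat G_j$.

Append to $H$, one at a time, the $\kappa-\nu_j$ rows below it. A row $h$ multiplies the Gram determinant by at most $1+|hH^+|^2$. This is $\OP(n)$, because $h$ is independent of $H$ and $\|H^+\|^2=\OP(n)$. Then append the remaining $\kappa$ columns. Each multiplies the Gram determinant by its squared distance to the span of the previous ones, which has mean at most $\kappa$. Hence $|\det\hat G_j|^2=\OP(n^{\kappa-\nu_j})\det(H^*H)$.
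\end{proof}

By \eqref{fclose} at $\delta=0$ and Cauchy's formula, $c_n-c_n^G=\oP(1)$. With Lemma \ref{lem:cn}, we conclude that $q^G=\OP(1)$ and $q-q^G=\oP(1)$ locally uniformly. Since $\sum_k(n\lambda_k)^{-1}\le q(1)$,
\begin{equation}\label{tight}
\sum_k(n\lambda_k)^{-1}+\sum_k(n\lambda_k^G)^{-1}=\OP(1).
\end{equation}
Consider the set of entire functions that equal $1$ at the origin, are bounded by $e^{T|z|}$, and have only negative real zeros. It is compact for locally uniform convergence. By \eqref{tight}, it contains $q$ and $q^G$ with probability close to one when $T$ is large. For $\varphi\in C_c([0,\infty))$, the sum of $\varphi(-z)$ over the zeros $z$ is continuous on this set by Hurwitz's theorem, hence uniformly continuous. Therefore
\begin{equation}\label{linear}
\sum_k\varphi(n\lambda_k)-\sum_k\varphi(n\lambda_k^G)\to0\qquad\text{in probability}.
\end{equation}

\subsection{The Gaussian limit}
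It remains to show that the Gaussian process converges, for both fields. We use a consistency argument in the spirit of \cite{OV}. Let $A_n=(Y^{G*}Y^G)^{-1}$. We claim that the upper left $L\times L$ corner of $A_n$ has the law of $A_L$.

Let $F_0$ be the span of $e_{L+1},\dots,e_n$ and put $F_j=G_jF_{j-1}$. Let $V_j$ be a frame of $F_j^\perp$, with $V_0=(e_1,\dots,e_L)$. The corner equals $(M^*M)^{-1}$, where
\[
M=V_r^*Y^GV_0=M_r\cdots M_1,\qquad M_j=V_j^*G_jV_{j-1}.
\]
Given the earlier matrices, $G_jV_{j-1}$ is a Ginibre matrix independent of $G_j|_{F_{j-1}}$, and hence of $V_j$. So the $M_j$ are independent Ginibre matrices of size $(L+\nu_j)\times(L+\nu_{j-1})$, which proves the claim.

The law of $A_n$ is rotation invariant. Thus $\sigma(A_L)$ has the law of $\sigma(A_n^{1/2}\Pi A_n^{1/2})$, where $\Pi$ is an independent uniformly distributed projection of rank $L$. We have $\E|\Pi_{ij}-\frac Ln\delta_{ij}|^2\le2L/n^2$. Working in an eigenbasis of $A_n$, we get
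\[
\E\Big[\big\|\tfrac1LA_n^{1/2}\Pi A_n^{1/2}-\tfrac1nA_n\big\|^2\,\Big|\,A_n\Big]\le\frac2L\Big(\frac{\tr A_n}n\Big)^2 .
\]
By \eqref{tight}, the laws of $\sigma(A_n)/n$ form a Cauchy sequence for the Prokhorov metric on $\ell^2$. Hence $\sum_k\delta_{n\lambda_k^G}$ converges to a process with no point at $0$. By \eqref{linear}, $\sum_k\delta_{n\lambda_k}$ has the same limit.

For $\F=\C$, this limit is identified by \cite[Theorem 5.3]{KZ}. Almost surely it has no point at a given $s$, so the gap probabilities converge as well. \qed

\section{Proof of Theorem \ref{thm:boson}}\label{sec:boson}
Apply Theorem \ref{thm:couple} to $X^T$ and put $\Delta=X^+-G^+$. With high probability $X$ has rank $2n$. Then $H=X^TJX$ satisfies $H^+=X^+J^{-1}(X^+)^T$, and
\[
H^+-(H^G)^+=\Delta J^{-1}(X^+)^T+G^+J^{-1}\Delta^T .
\]
The coupling is invariant under row permutations. We may therefore replace $J^{-1}$ by $\Omega=PJ^{-1}P^T$, where $P$ is an independent uniform permutation matrix.

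The antisymmetric matrix $\Omega$ encodes a uniform perfect matching of $2n$ points, with an independent uniform sign on each pair. Its entries above the diagonal are centered and uncorrelated, with variance $1/(2n-1)$. So, for deterministic $A$ and $B$,
\[
\E\|A\Omega B\|^2\le\frac{2\|A\|^2\|B\|^2}{2n-1}.
\]
It follows that $\|(H^G)^+\|=\OP(\sqrt n)$ and $\|H^+-(H^G)^+\|=\oP(\sqrt n)$. The nonzero singular values of $H^+$ are the numbers $1/\omega_k$, each taken twice. Hence
\begin{equation}\label{omega}
\sum_k\frac1{n(\omega_k^G)^2}=\OP(1),\qquad\sum_k\Big(\frac1{\sqrt n\,\omega_k}-\frac1{\sqrt n\,\omega_k^G}\Big)^2=\oP(1).
\end{equation}
For $\varphi\in C_c([0,\infty))$, the function $x\mapsto\varphi(1/x)$ is uniformly continuous and vanishes near $0$. By \eqref{omega}, only $\OP(1)$ terms of $\sum_k\big(\varphi(\sqrt n\,\omega_k)-\varphi(\sqrt n\,\omega_k^G)\big)$ are nonzero, and this sum tends to zero in probability.

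The $\omega_k^G$ have the density \eqref{MB} with $\theta=2$ \cite{LSZ}. So the points $\sqrt n\,\omega_k^G$ converge on $(0,\infty)$ to the Wright process \cite{B}. The first bound in \eqref{omega} prevents points from escaping to $0$, and the theorem follows. \qed

\section{Proof of Theorem \ref{thm:word}}\label{sec:word}
When letters repeat, we cannot insert independent permutations. We insert the same one in every position, and use bounds on the entries. Call a random $n\times n$ matrix $a$ \emph{flat} if $\|a\|=\OP(1)$ and, for every $\epsilon>0$, with high probability its entries are bounded by $n^{-1+\epsilon}$ and its row and column sums by $n^{-1/2+\epsilon}$. By Lemma \ref{lem:entries}, the matrices $X_b^{-1}/\sqrt n$ and $G_b^{-1}/\sqrt n$, and hence their difference, are flat.

\begin{lemma}\label{lem:word}
Let $a_0,\dots,a_q$ be deterministic $n\times n$ matrices with entries bounded by $n^{-1+\epsilon}$, and with row and column sums bounded by $n^{-1/2+\epsilon}$. For a uniform permutation matrix $P$ and $n\ge2q$,
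\[
n^q\,\E\|a_0Pa_1\cdots Pa_q\|^2\le C_q\prod_{l=0}^q\|a_l\|^2+C_q\,n^{-1/2+(2q+2)\epsilon}.
\]
\end{lemma}
\begin{proof}
Expand the squared norm. Each term has $2q+2$ factors, which are entries of the $a_l$ or their conjugates, and it also contains $\prod_{s=1}^{2q}P_{x_sy_s}$. There are two further outer indices. The mean of $\prod_sP_{x_sy_s}$ vanishes unless the equalities among the $x_s$ and those among the $y_s$ define the same partition $\pi$ of $\{1,\dots,2q\}$. In that case it equals $(n-|\pi|)!/n!$, where $|\pi|$ is the number of blocks.

By M\"obius inversion, the expectation is bounded by a constant times a sum of terms $n^{-|\pi|}|S(\pi_1,\pi_2)|$. Here $\pi_1,\pi_2$ are equal to or coarser than $\pi$. The sum $S(\pi_1,\pi_2)$ runs over the outer indices, all $x$ constant on the blocks of $\pi_1$, and all $y$ constant on the blocks of $\pi_2$.

An index that belongs to a singleton block occurs in only one factor. Let $h$ be the number of factors that contain such an index, and first sum over one such index in each of them. The bounds on row and column sums give
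\[
n^{-|\pi|}|S(\pi_1,\pi_2)|\le n^{\chi+(2q+2)\epsilon},\qquad\chi=|\pi_1|+|\pi_2|-|\pi|-\frac h2-2q .
\]
If $\pi_i$ has $s_i$ singletons, then $h\ge s_i$ and $|\pi_i|\le q+s_i/2$. Hence $\chi\le\min(|\pi_1|,|\pi_2|)-|\pi|-q$, and so $\chi\le-q-1$ unless $\pi_1=\pi_2=\pi$.

Suppose that $\pi_1=\pi_2=\pi$. If $\pi$ has $s\ge1$ singletons, then both factors adjacent to each singleton position are counted in $h$. So $h\ge s+1$ and $\chi\le-q-\frac12$. If $\pi$ has no singleton, then $\chi=|\pi|-2q$, which is at most $-q-1$ unless $\pi$ is a pairing.

For a pairing, each index occurs in exactly two distinct factors. Then $S(\pi,\pi)$ is a product of traces, each of a product of at least two of the matrices, possibly transposed or conjugated. Therefore $|S(\pi,\pi)|\le\prod_l\|a_l\|^2$.
\end{proof}

Take $q=r-1$. Then $Y^{-1}/\sqrt n$ is $n^{q/2}$ times a product of $r$ matrices $X_b^{-1}/\sqrt n$. Write $(Y^{-1}-(Y^G)^{-1})/\sqrt n$ as a telescoping sum. Each term is $n^{q/2}$ times a product of $r$ flat matrices, one of which has norm $\oP(1)$. Their joint law is unchanged when all are multiplied on the right by the same permutation. We insert such a permutation and apply Lemma \ref{lem:word} conditionally, with $\epsilon$ small. This gives
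\[
\|Y^{-1}-(Y^G)^{-1}\|=\oP(\sqrt n).
\]

It remains to treat the Gaussian word. Write $G_b^{-1}/\sqrt n=U_b\Sigma_bV_b^*$, where $\Sigma_b$ is the diagonal matrix of singular values and $U_b,V_b$ are Haar distributed, all independent. Let $\Sigma_b^K$ keep only the first $K$ diagonal entries. By Lemma \ref{lem:sv}, $\|\Sigma_b-\Sigma_b^K\|\rightsquigarrow0$ as $n\to\infty$ and then $K\to\infty$.

Both $U_b\Sigma_b^KV_b^*$ and $U_b(\Sigma_b-\Sigma_b^K)V_b^*$ are flat. Indeed, for deterministic $\Sigma$ and unit vectors $w,w'$, concentration on the sphere, applied to $U_b^*w$ and then to $V_b^*w'$, gives $|w^*U_b\Sigma V_b^*w'|\le n^{-1+\epsilon}\|\Sigma\|$ outside an event of superpolynomially small probability. The same telescoping argument now shows that replacing every $\Sigma_b$ by $\Sigma_b^K$ changes $(Y^G)^{-1}/\sqrt n$ by a matrix whose norm is $\rightsquigarrow0$.

The truncated word has the singular values of
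\[
\Sigma^K_{i_r}\big(\sqrt n\,V_{i_r}^*U_{i_{r-1}}\big)\Sigma^K_{i_{r-1}}\cdots\big(\sqrt n\,V_{i_2}^*U_{i_1}\big)\Sigma^K_{i_1}.
\]
The first $K$ columns of the Haar matrices are orthonormalizations of independent Gaussian vectors. By the central limit theorem, the $K\times K$ corners of the matrices $\sqrt n\,V_a^*U_b$ converge jointly to independent Ginibre matrices. For fixed $K$, the singular values of the truncated word thus converge to \eqref{wordlimit}. As in Lemma \ref{lem:sv}, the laws of $\sigma(Y^+)/\sqrt n$ form a Cauchy sequence, and their limit is that of \eqref{wordlimit} as $K\to\infty$. \qed

\begin{thebibliography}{99}\small
\bibitem{AIK} G. Akemann, J.R. Ipsen and M. Kieburg, Products of rectangular random matrices: singular values and progressive scattering, \emph{Phys. Rev. E} 88 (2013).
\bibitem{AGT} N. Alexeev, F. G\"otze and A. Tikhomirov, On the singular spectrum of powers and products of random matrices, \emph{Dokl. Math.} 82 (2010).
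\bibitem{B} A. Borodin, Biorthogonal ensembles, \emph{Nuclear Phys. B} 536 (1999).
\bibitem{CLM} C. Charlier, J. Lenells and J. Mauersberger, Higher order large gap asymptotics at the hard edge for Muttalib--Borodin ensembles, arXiv:1906.12130.
\bibitem{CLM2} C. Charlier, J. Lenells and J. Mauersberger, The multiplicative constant for the Meijer-$G$ kernel determinant, \emph{Nonlinearity} 34 (2021).
\bibitem{CL} Z. Che and P. Lopatto, Universality of the least singular value for sparse random matrices, \emph{Electron. J. Probab.} 24 (2019).
\bibitem{CGS} T. Claeys, M. Girotti and D. Stivigny, Large gap asymptotics at the hard edge for product random matrices and Muttalib--Borodin ensembles, \emph{Int. Math. Res. Not.} (2019).
\bibitem{FILZ} P.J. Forrester, J.R. Ipsen, D.-Z. Liu and L. Zhang, Orthogonal and symplectic Harish-Chandra integrals and matrix product ensembles, \emph{Random Matrices Theory Appl.} 8 (2019).
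\bibitem{G} V.L. Girko, The central limit theorem for random determinants, \emph{Theory Probab. Appl.} 24 (1979).
\bibitem{H} W. Hoeffding, A combinatorial central limit theorem, \emph{Ann. Math. Statist.} 22 (1951).
\bibitem{KM} A.B.J. Kuijlaars and L.D. Molag, The local universality of Muttalib--Borodin biorthogonal ensembles with parameter $\theta=\frac12$, \emph{Nonlinearity} 32 (2019).
\bibitem{KZ} A.B.J. Kuijlaars and L. Zhang, Singular values of products of Ginibre random matrices, multiple orthogonal polynomials and hard edge scaling limits, \emph{Comm. Math. Phys.} 332 (2014).
\bibitem{Lou} M. Louvaris, Universality of the least singular value and singular vector delocalization for L\'evy non-symmetric random matrices, preprint (2022).
\bibitem{LSZ} T. Lueck, H.-J. Sommers and M.R. Zirnbauer, Energy correlations for a random matrix model of disordered bosons, \emph{J. Math. Phys.} 47 (2006).
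\bibitem{M} L.D. Molag, The local universality of Muttalib--Borodin ensembles when the parameter $\theta$ is the reciprocal of an integer, \emph{Nonlinearity} 34 (2021).
\bibitem{NV} H.H. Nguyen and V.H. Vu, Normal vector of a random hyperplane, \emph{Int. Math. Res. Not.} (2018).
\bibitem{OV} G. Olshanski and A. Vershik, Ergodic unitarily invariant measures on the space of infinite Hermitian matrices, \emph{Amer. Math. Soc. Transl. Ser. 2} 175 (1996).
\bibitem{RT} E. Rebrova and K. Tikhomirov, Coverings of random ellipsoids, and invertibility of matrices with i.i.d.\ heavy-tailed entries, \emph{Israel J. Math.} 227 (2018).
\bibitem{TV} T. Tao and V. Vu, Random matrices: the distribution of the smallest singular values, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{T} K. Tatarko, An upper bound on the smallest singular value of a square random matrix, \emph{J. Complexity} 48 (2018).
\bibitem{W} D. Wang, Hard edge universality of Muttalib--Borodin ensembles with real parameter $\theta$, arXiv:2312.14840.
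\bibitem{WZ} D. Wang and L. Zhang, A vector Riemann--Hilbert approach to the Muttalib--Borodin ensembles, \emph{J. Funct. Anal.} 282 (2022).
\end{thebibliography}
\end{document}
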